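# Contact stationary surfaces in every dimension: sharp regularity and bounds on the number of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pigati and Rivière proved that a parametrized Hamiltonian stationary Legendrian varifold in a Sasakian 5-manifold is a smooth immersion away from isolated points. We prove this in every contact manifold of dimension at least five with a compatible metric, and for real multiplicities. We also prove that tangent cones are unique, with a rate, and that the map is $C^{1,\sqrt2-1}$, which is sharp. Finally, we prove strong compactness and a priori bounds on the number of singular points.

## 1. Introduction

Let $(M^{2n+1},\alpha)$, $n\ge2$, be a contact manifold. Let $g=\frac12d\alpha(\cdot,J\cdot)$ be a smooth compatible metric on $\ker\alpha$. We write $d$ for the Carnot–Carathéodory distance, $B_R(\mathbf p)$ for its balls, and $D_r(a)$ for discs in $\mathbb C$.

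A **solution** $(\Sigma,u,N)$ consists of a connected Riemann surface $\Sigma$, a nonconstant weakly conformal map $u\in W^{1,2}_{loc}\cap L^\infty_{loc}(\Sigma,M)$ with $u^*\alpha=0$, and a measurable function $N:\Sigma\to[1,\infty)$. We require that the mass $\mu=\frac12N|Du|^2_g$ be locally finite and that
$$\int_U N\operatorname{tr}u^*(\mathcal L_Wg)=0\tag{1}$$
for almost every $U\Subset\Sigma$ and every contact vector field $W$ compactly supported in $M\setminus u(\partial U)$. Here "almost every $U$" means $U=\{f>c\}$ for any $f\in C_c^\infty(\Sigma)$ and almost every $c>0$.

When $M$ is Sasakian, $n=2$ and $N$ is integer valued and locally bounded, these are the PHSLVs of [PR]. As in [PR, (VIII.1)], we use the area bound
$$\mu\big(u^{-1}(B_R(\mathbf p))\big)\le\Lambda R^2\qquad\text{for all }\mathbf p,\ R.\tag{A}$$
It holds automatically if $\Sigma$ is closed, by Lemma 1 below.

A **cone map** of type $(p,q)$, where $p,q\ge1$ are integers, is a map
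$$\Phi(re^{i\theta})=r^{\sqrt{pq}}\big(\sqrt q\,e^{ip\theta}A+\sqrt p\,e^{-iq\theta}B\big),\tag{2}$$
with $A,B\in\mathbb C^n$ Hermitian orthogonal and $|A|=|B|>0$. It covers a plane if $p=q$ and a Schoen–Wolfson cone otherwise.

### Previous results

Schoen and Wolfson [SW] developed the theory for *minimizing* Lagrangian surfaces in symplectic 4-manifolds, including tangent cones and strong compactness. Qiu [Q] extended their regularity theory to minimizing isotropic discs in $\mathbb R^{2n}$. Orriols [O] proved that minimizing Legendrian currents have a dense regular set.

For general critical points, the best result I know is [PR, Theorems I.8 and VIII.1]. It concerns Sasakian 5-manifolds and integer $N$. It says that $N$ is constant and that $u$ is a smooth immersion away from isolated branch points and conical points. There the blow-ups at a point are shown to be isometric to one another, and no bound is given on the number of singular points.

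Expansions at conical points in flat $\mathbb C^2$ appear in [GOR]. The compactness theorem of Chen and Ma [CM] assumes bounded Willmore energy, and the Allard-type theorem of Ding [D] assumes a single-valued phase. Both hypotheses exclude conical points.

### New results

**Theorem A.** *Let $(\Sigma,u,N)$ be a solution that satisfies (A), for some $\Lambda$, in a neighbourhood of each point. Then $N$ is a.e. constant, $u\in C^{1,\sqrt2-1}_{loc}$, and $u$ is a smooth immersion outside a closed discrete set $S$.*

*Let $a\in S$. Take a conformal coordinate $\zeta$ centred at $a$, and write $u=(v,t)$ in a Darboux chart normalized at $u(a)$ (see §2). Then there are a unique cone map $\Phi$, with $pq\ge2$, and $\gamma'>0$ such that*
$$|D^j(v-\Phi)|\le C|\zeta|^{\sqrt{pq}+\gamma'-j}\quad(j=0,1,2),\qquad |t|\le C|\zeta|^{2\sqrt{pq}+\gamma'}.$$

**Theorem B.** *Let $M$ be closed. There is $\varepsilon_M>0$ such that every solution on $D_2$ satisfying (A) and $\operatorname{diam}u(D_2)\le\varepsilon_M$ obeys*
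$$\#(S\cap D_1)\le C(M,\Lambda),\qquad \|u\|_{C^{1,\sigma}(D_1)}\le C(M,\Lambda,\sigma)\quad(0<\sigma<\sqrt2-1).$$
*Every sequence of such solutions has a subsequence converging in $C^1_{loc}$ to a constant or to a solution. In the second case the multiplicities converge, and the convergence is smooth away from the singular set of the limit.*

**Theorem C.** *Let $M$ be closed, and suppose that the Reeb flow preserves $g$, as it does when $M$ is Sasakian. Let $\Sigma$ be closed and $\mu(\Sigma)\le\mathcal A$. Then $\#S$ is bounded in terms of $M$, $\mathcal A$ and the Riemann surface $\Sigma$. In particular, for spheres,*
$$\#S\le C(M,\mathcal A).$$
*Suppose in addition that (1) holds whenever $\alpha(W)$ is locally constant near $u(\partial U)$; this is the PHSLV$^*$ condition of [PR]. Then $\#S\le C(M,\mathcal A,\operatorname{genus}\Sigma)$.*

Theorem A removes the restrictions on dimension, ambient geometry and multiplicity from the regularity theorem of [PR]. To my knowledge, Theorems B and C are new even for Sasakian 5-manifolds. Theorem C applies, for example, to the min-max spheres of [PR].

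The exponent $\sqrt2-1$ is attained by the cone of type $(1,2)$, which even minimizes area among Lagrangian discs [GLO]. In Sasakian 5-manifolds, $u$ is also known to be $C^\infty$ across branch points [SW, PR]. I do not claim this in general.

The proof does not use the regularity theorems of [SW], [Q] or [PR]. Its main steps are a direct doubling estimate and an $\varepsilon$-regularity theorem valid for every multiplicity. These replace the induction on multiplicity in [PR]. When $n>2$ there is no Lagrangian angle, and we use a Lagrange multiplier in its place.

## 2. Monotonicity

### Charts

Let $\mathbb H=\mathbb C^n\times\mathbb R$, with coordinates $(z,t)$. Let $g_0=\langle\cdot,\cdot\rangle$ be the real inner product, $J=i$ and $\omega=\langle J\cdot,\cdot\rangle$. The contact form is $\omega(z,dz)-dt$. The group law is $(z,t)(z',t')=(z+z',t+t'+\omega(z,z'))$, and the dilations are $(z,t)\mapsto(sz,s^2t)$.

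The fields $X_e=\partial_e+\omega(z,e)\partial_t$ identify each contact plane with $\mathbb C^n$. Define $\nabla F$ by $\langle\nabla F,e\rangle=X_eF$. Put
$$\varrho=\tfrac12|z|^2,\qquad \mathfrak r=(|z|^4+4t^2)^{1/4},\qquad\chi_R=\chi(\mathfrak r/R),$$
where $\chi\ge0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

By Darboux's theorem, $M$ is locally $\mathbb H$, with $g$ a field of positive symmetric symplectic matrices. Cutting off $\log g$ extends it to $\mathbb H$. We say that such a metric has **size $\kappa\ge0$** if
$$g(0)=g_0,\qquad g(\mathbf p)\le4g(\mathbf p')\ \text{ for all }\mathbf p,\mathbf p',\qquad|X^jg|_g\le C_j\kappa^j\quad(j\ge1).$$
The $C_j$ are fixed so that the finitely many charts in use have size $1$. For these metrics $d(0,\cdot)$ is comparable to $\mathfrak r$.

To **normalize at $\mathbf p$ with scale $s$** means to left translate $\mathbf p$ to $0$, apply a linear symplectic map carrying $g(\mathbf p)$ to $g_0$, and dilate by $1/s$. Lengths are divided by $s$, and the new metric has size $s\kappa$. If no scale is mentioned, $s=1$.

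Contact fields have the form $W_F=X_\xi+2F\partial_t$ with $\xi=-J\nabla F$. For an isotropic 2-plane $P$ with $g$-orthonormal basis $e_1,e_2$, set
$$\mathcal D_gF=\tfrac12\operatorname{tr}_P\mathcal L_{W_F}g=\sum_i\Big[g(X_{e_i}\xi,e_i)+\tfrac12(W_Fg)(e_i,e_i)\Big].\tag{3}$$
Writing $\mathcal D=\mathcal D_{g_0}$, we have
$$|\mathcal D_gF-\mathcal DF|\le C\big(\kappa\mathfrak r|X^2F|+\kappa|XF|+\kappa^2|F|\big).\tag{4}$$

A solution $u=(v,t)$ satisfies $Dt=\omega(v,Dv)$, and hence $\omega(\partial_1v,\partial_2v)=0$. Let $V$ be the image of $\mu$ under $\zeta\mapsto(\zeta,\operatorname{im}Dv(\zeta))$. Then (1) reads $\int_U\mathcal D_gF\,dV=0$. Functions on $\mathbb H$ are tacitly composed with $u$, and are cut off away from $u(\overline U)$ when necessary.

### The monotonicity identity

Let $z^P$ be the projection of $z$ on $P$, and let $z^\nu$ be its component orthogonal to $P\oplus JP$. If $F=F(\varrho,t)$, then $\xi=F_tz-F_\varrho Jz$, so
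$$\mathcal DF=2F_t+F_{\varrho t}\big(|z^P|^2-|(Jz)^P|^2\big)+(F_{tt}-F_{\varrho\varrho})\langle z^P,(Jz)^P\rangle.\tag{5}$$
Take $\vartheta_r=\arg(\varrho+r^2+it)$. This is a regularization of Rivière's Hamiltonian $\vartheta_0$ [R]. Since $2\varrho=|z^P|^2+|(Jz)^P|^2+|z^\nu|^2$, formula (5) gives
$$Q_r:=\mathcal D\vartheta_r=\frac{2\,|(\varrho+r^2)(Jz)^P-tz^P|^2}{((\varrho+r^2)^2+t^2)^2}+\frac{|z^\nu|^2+2r^2}{(\varrho+r^2)^2+t^2}.\tag{6}$$
The first term equals $2|(\nabla\vartheta_r)^P|^2$. Write $Q=Q_0$ and
$$\Theta(U,R)=\int_U\big(\chi_RQ-\mathcal D(\chi_R\vartheta_0)\big)\,dV.$$
This integrand is continuous, bounded by $CR^{-2}$, and supported in $\{R\le\mathfrak r\le2R\}$.

**Lemma 1.** *There is $\varepsilon_0>0$ with the following property. Suppose that $\kappa R\le\varepsilon_0$ and that $\int_U\mathcal D_gF\,dV=0$ for all $F$ supported in $\{\mathfrak r\le2R\}$. Put $\mathcal M(r)=r^{-2}\mu(U\cap\{\mathfrak r\le r\})$. Then $\mathcal M(r)\le C\mathcal M(2R)$ for $r\le2R$, and*
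$$\limsup_{r\to0}\Big|\int_U\chi_RQ_r\,dV-\Theta(U,R)\Big|\le\delta:=C\kappa R\,\mathcal M(2R).$$

Only the part of $U$ mapped into $\{\mathfrak r\le2R\}$ matters here, so $u(U)$ need not lie in the chart.

*Proof.* Test with $\chi_R\vartheta_r$, where $r\le R$. By (4),
$$\Big|\int_U\mathcal D(\chi_R\vartheta_r)\,dV\Big|\le C\kappa\int_{U\cap\{\mathfrak r\le2R\}}\frac{d\mu}{\mathfrak r+r}\le C\kappa R\sup_{[r,2R]}\mathcal M.$$
By (6), $Q_r\ge0$ everywhere and $Q_r\ge cr^{-2}$ on $\{\mathfrak r\le r\}$. Hence
$$\mathcal M(r)\le C\mathcal M(2R)+C\kappa R\sup_{[r,2R]}\mathcal M.$$
Take the supremum over $r\ge r_0>0$ and absorb the last term. This proves the first claim. The second follows by letting $r\to0$ in the first display. ∎

**Lemma 2.** *A solution is continuous, and (1) holds for every open $U\Subset\Sigma$. If $a\in U$, $R\le d(u(a),u(\partial U))$, and $R$ is at most a fixed multiple of the chart scale, then*
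$$\mu\big(U\cap u^{-1}(B_R(u(a)))\big)\ge cR^2.\tag{L}$$
*In $\mathbb H$, the last restriction is $\kappa R\le\varepsilon_0$.*

*Proof.* We follow the outline of [PR, §VI]. Call $a$ *generic* if it is an $L^2$ Lebesgue point of $u$ and $Du$, a point of approximate continuity of $N$, and $Du(a)\ne0$.

Let $a$ be generic. Since $u$ is horizontal along almost every line, $\phi=d(u,u(a))$ satisfies $|D\phi|\le|Du|$. Summing the Poincaré inequality over dyadic radii shows that the mean of $\phi$ on $D_r(a)$ is at most $Cr|Du(a)|$ for small $r$. So $\phi\le2Cr|Du(a)|$ on half of this disc, and that half has mass at least $cr^2|Du(a)|^2$. Lemma 1 now gives (L) for generic $a$ and almost every $U$.

By the Courant–Lebesgue lemma, every point lies in discs $U$ with $\mu(U)$ and $\operatorname{diam}u(\partial U)$ arbitrarily small. By (L), the function $(d(u,u(\partial U))-C\mu(U)^{1/2})_+$ vanishes at the generic points of $U$. Its gradient therefore vanishes a.e. Its trace is zero, so it vanishes identically. This proves continuity.

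For general $U$, the set $U\cap u^{-1}(\operatorname{spt}W)$ is compact, so $U$ can be replaced by an admissible superlevel set. Finally, if $u(a)\notin u(\partial U)$, then $u(a)$ is a limit of images of generic points of $U$. Otherwise a truncation of $d(u,u(a))$ would be nonconstant with zero gradient on the component of $U$ containing $a$. So (L) holds at every point. ∎

**Lemma 3.** *In the setting of Lemma 1, assume $\mathfrak r>2R$ on $\partial U$.*

1. *We have $\int_U\chi_RQ\,dV\le C\mathcal M(2R)$. If $0\notin u(U)$, then $\Theta\le\int_U\chi_RQ\,dV+\delta$.*
2. *If $0\in u(U)$, then $\Theta\ge c-\delta$.*
3. *If $u(a)=0$ at a generic point $a\in U$, then $\Theta\ge4\pi N(a)-\delta$.*

*An isotropic plane through $0$ with multiplicity $m$ has $\Theta=4\pi m$.*

*Proof.* Part 1 follows from Lemma 1 by Fatou's lemma and dominated convergence. Part 2 follows from (L) and (6).

For part 3, take $a=0$ and $L=Dv(0)$. Then $v(r\zeta)/r\to L\zeta$ in $W^{1,2}_{loc}$. Since $L$ is isotropic, the mean of $|Dt|$ on $D_r$ is $o(r)$. By the dyadic Poincaré argument, the mean of $|t|$ is $o(r^2)$. Fatou's lemma and (6) give
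$$\liminf_{r\to0}\int_U\chi_RQ_r\,dV\ge N(0)\int_{\mathbb R^2}\frac{2\,dx}{(1+|x|^2/2)^2}=4\pi N(0).$$
For a plane this computation is an equality. ∎

## 3. Doubling and limits

Fix $\Lambda$. Constants may depend on it from now on. A **local solution** is a solution on a domain $\Omega\subset\mathbb C$, with values in $\mathbb H$ with a metric of size $\kappa$, that satisfies (A) and $\kappa\operatorname{diam}u(\Omega)\le\varepsilon_0$. We take $\varepsilon_0$ small, independently of $\Lambda$. Put
$$s(a,r)=\max_{\overline D_r(a)}d(u,u(a)).$$

**Lemma 4.** *There is $\gamma>0$ such that, whenever $\overline D_{4r}(a)\subset\Omega$:*

* (a) *$0<s(a,2r)\le Cs(a,r)$;*
* (b) *for some $\rho\in(r,2r)$, we have $d(u,u(a))\ge c\,s(a,r)$ on $\partial D_\rho(a)$;*
* (c) *$c\,s(a,r)^2\le\mu(D_r(a))\le\Lambda s(a,r)^2$;*
* (d) *$s(a,\rho)\le C(\rho/r)^\gamma s(a,r)$ for $\rho\le r$;*
* (e) *if $u(a)=0$, then $\int_{D_r(a)}Q\,dV\le C$.*

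*Moreover, every fibre of $u$ has at most $C$ points.*

*Proof.* We first show that every disc $U\Subset\Omega$ satisfies
$$\operatorname{diam}u(U)\le C\operatorname{diam}u(\partial U).\tag{7}$$
Normalize at a point of $u(\partial U)$, take $\rho>\max_{\partial U}\mathfrak r$, and test with $F=(1-\chi_\rho)t$. Since $\mathcal Dt=2$, estimate (4) gives $|\mathcal D_gF|\le C$ on $u(U)$, and $\mathcal D_gF\ge1$ where $\mathfrak r>2\rho$. By (A), $\mu(U)\le C\rho^2$. Now (L) gives (7).

For $R_2\ge2R_1>0$, let $\phi$ be the truncation to $[0,1]$ of
$$\frac{\log(d(u,u(a))/R_1)}{\log(R_2/R_1)}.$$
Summing (A) over dyadic shells gives $\int|D\phi|^2\le C/\log(R_2/R_1)$.

(a) Take $R_2=c\,s(a,2r)$, and suppose that $s(a,r)<R_1\le R_2/2$. Then $\phi=0$ on $D_r(a)$. By (7), $\phi$ attains the value $1$ on each circle $\partial D_\rho(a)$ with $2r<\rho<4r$. The Sobolev inequality on these circles and the Poincaré inequality on $D_{4r}(a)$ give $\int|D\phi|^2\ge c$. So $R_2\le CR_1$, which proves the upper bound. If $u$ were constant on a disc, this bound would make it constant on $\Omega$.

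(b) Take $R_2=c\,s(a,r)$, and let $R_2/R_1$ be a large constant. Then $\operatorname{osc}\phi<1$ on some circle with $r<\rho<2r$. By (7), $\max\phi=1$ on that circle, so $\phi>0$ there.

(c) This follows from (a), (b), (L) and (A).

(d) For almost every $\rho'\in(\rho,r)$, (7) gives $s(a,\rho)^2\le C\rho'\int_{\partial D_{\rho'}(a)}|Du|^2$. Integrating against $d\rho'/\rho'$ yields $s(a,\rho)^2\log(r/\rho)\le Cs(a,r)^2$. Now iterate.

(e) Apply Lemma 3(1) on the disc from (b), with $R=c\,s(a,r)$. Use $Q\le CR^{-2}$ where $\mathfrak r\ge R$.

Finally, (b) and (L) show that each point of $u^{-1}(\mathbf p)$ contributes $cR^2$ to (A) for small $R$. This bounds the fibres. ∎

Consider local solutions $u_k$ whose domains eventually contain each compact subset of a domain $\Omega$, with $\kappa_k$ bounded. Suppose that on some disc the $u_k$ are uniformly bounded and their images have diameter bounded below. Lemma 4, applied along chains of discs, gives a subsequence with
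$$u_k\to u\ \text{in }C^0_{loc},\quad v_k\rightharpoonup v\ \text{in }W^{1,2}_{loc},\quad V_k\rightharpoonup V,\quad g_k\to g\ \text{in }C^\infty_{loc},\quad\kappa_k\to\kappa.$$
We call $(u,V,g)$ a **limit**, and write $\mu$ for the projection of $V$ to $\Omega$. We do not yet know that $u$ is conformal or that $V$ is induced by $u$.

Horizontality, stationarity, (A) and (L) pass to limits. By lower semicontinuity, so does
$$\int|\langle e,Dv\rangle|^2\le C\int|e^P|^2\,dV\qquad\text{for all }e\in C_c(\Omega,\mathbb C^n).\tag{T}$$
In particular $|Dv|^2\le C\mu$. The proofs of Lemmas 1, 3(1), 3(2) and 4 use only these properties, so they hold for limits.

A **rescaling at $a$ with radius $r$ and scale $s$** is the map $u(a+r\,\cdot)$, normalized at $u(a)$ with scale $s$. Rescalings of limits are limits. By a diagonal argument, limits of limits are limits. A **blow-up** is a limit of rescalings at $a$ with $r\to0$ and $s=s(a,r)$. It is defined on $\mathbb C$ and has $\kappa=0$.

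## 4. Planar limits

Let $P_0=\mathbb R^2\subset\mathbb C^n$. Write $z=x+Jy+w$, with $x,y\in P_0$ and $w\perp P_0\oplus JP_0$. When discussing holomorphicity we identify $P_0$ with $\mathbb C$.

A limit is **planar** on a connected open set $U$ if $\kappa=0$ and $P$ is constant $V$-a.e. over $U$. By (T), after an isometry we may assume that $P=P_0$ and $u=(x,0)$ on $U$.

**Lemma 5.** *For such a limit, $\det Dx$ does not change sign on $U$, and $\mu=m|\det Dx|$ for a constant $m>0$.*

*Proof.* For a vector field $b$ on $P_0$, the function $F=\langle b(x),y\rangle$ has $\mathcal DF=\operatorname{div}b$ along $P_0$. So for $U'\Subset U$, the measure $x_\#(\mu|_{U'})$ has locally constant density off $x(\partial U')$. By Lemma 4(b) and (L), the map $x$ is open. Its fibres are finite.

By Stoïlow's theorem, a continuous open discrete planar map is a holomorphic map composed with a homeomorphism. Thus, off a discrete set, $x$ is a local homeomorphism with a fixed orientation. There the degree formula identifies $\pm\det Dx$ with the pullback of Lebesgue measure. So $\mu=\pm m\det Dx$ with $m$ locally constant, and hence constant. The discrete set has no mass by (A). ∎

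Define $\mathcal J(a,r)=\int\chi(4|\zeta-a|/r)\det Dx$.

**Lemma 6.** *There is $\eta>0$ such that a local solution has $\mathcal J(a,r)\ne0$ whenever $\overline D_{4r}(a)\subset\Omega$ and*
$$|g(u(a))-g_0|+\kappa s(a,r)\le\eta,\qquad\int_{D_r(a)}|P-P_0|^2dV\le\eta\,\mu(D_r(a)).$$

*Proof.* Otherwise, rescale counterexamples with $\eta\to0$. The limit is planar on $D_1$. Jacobians converge in distributions, so the limit has $\mathcal J(0,1)=0$. This contradicts Lemmas 5 and 4(c). ∎

The next proof adapts the continuity argument across scales of [PR, §X]. It tracks orientation instead of multiplicity.

**Lemma 7.** *Suppose that local solutions converge to a limit that is planar on $U$. Then $x$ is holomorphic or antiholomorphic on $U$, and*
$$Dv_k\to Dv,\qquad N_kDv_k\to mDv\qquad\text{in }L^2_{loc}(U).$$

*Proof.* Say $\det Dx\ge0$. Fix a compact set $K\subset U$ and a small $r$. For large $k$ we have $\mathcal J_k(a,r)>0$ for all $a\in K$.

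Let $K_k$ be the set of $a\in K$ at which the integral hypothesis of Lemma 6 fails for some radius at most $r$. Besicovitch's covering theorem gives $\mu_k(K_k)\to0$. For $a\in K\setminus K_k$, the continuous function $\mathcal J_k(a,\cdot)$ has no zero on $(0,r]$, so it is positive. Hence $\det Dx_k\ge0$ a.e. on $K\setminus K_k$.

By conformality, $\frac12|Dv_k|^2-\det Dx_k\to0$ in $L^1_{loc}$. Therefore
$$\tfrac12|Dv_k|^2\rightharpoonup\det Dx\le\tfrac12|Dv|^2.$$
Lower semicontinuity forces equality. So $x$ is holomorphic and the convergence is strong.

Lemmas 3(3) and 4(b) give $N_k\le C$ at generic points. Near a point where $Dx\ne0$, choose a disc $U'$ on which $x$ is injective, and a small $R$. For $a$ in a smaller disc, the quantity $\Theta_k(U',R)$, normalized at $u_k(a)$, tends uniformly to $4\pi m$. So $N_k\le m+o(1)$ at generic points there.

On the other hand, $(m-N_k)|Dv_k|^2\rightharpoonup0$. Together these facts give $|m-N_k||Dv_k|^2\to0$ in $L^1$ near that point. Equi-integrability handles the isolated zeros of $Dx$. ∎

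## 5. Regularity for arbitrary multiplicity

Call a limit **$\varepsilon$-flat** if $\overline D_2\subset\Omega$, $u(0)=0$, and
$$\max_{\overline D_1}|u(\zeta)-(\zeta,0)|<\tfrac1{100},\qquad E:=\int_{\overline D_1}|P-P_0|^2dV+\sqrt\kappa<\varepsilon.$$
The first norm is Euclidean.

**Lemma 8.** *There is $\lambda\in(0,\frac1{100})$ such that the following holds for all small $\varepsilon_1$. An $\varepsilon_1$-flat local solution has a rescaling at $0$, with radius $\lambda$ and scale in $[0.9\lambda,1.1\lambda]$, that is $\varepsilon_1$-flat with excess at most $E/2$.*

*Proof.* We use Allard's blow-up scheme [A], with the biharmonic linearization of [SW]. It suffices to prove the conclusion along a subsequence of any sequence with $E_k\to0$. Constants below do not depend on $\lambda$.

By Lemma 7, the limit on $D_1$ is $(x,0)$ with $x$ holomorphic, and $|x'-1|\le1/25$ on $D_{3/4}$. Take the scale $s=\lambda|x'(0)|$. For small $\lambda$, after a rotation of $P_0$, the first flatness condition holds for the rescaled limit. So it holds for large $k$, even after further rotations tending to the identity. It remains to estimate the excess, and we may assume $E_k>0$.

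Put $h=Jy+w$ and $f=\frac12(\langle x,y\rangle-t)$. Then
$$\nabla f=y-\tfrac12Jw,\qquad Df_k=\langle y_k,Dx_k\rangle-\tfrac12\omega(w_k,Dw_k).\tag{8}$$
After left translations tending to the identity, $h_k$ and $f_k$ have mean zero on $D_1$.

Lemma 4 gives $\mu_k(D_\rho(a)\cap D_1)\le C\rho^{2\gamma}$. For such measures, Adams' trace inequality [M, §1.4] gives
$$\|\phi\|_{L^4(D_1,\mu_k)}\le C\|\phi\|_{W^{1,2}(D_1)}.\tag{9}$$
We have $\int_{D_1}|Dh_k|^2\le CE_k$. By (8) and (9), both $h_k/\sqrt{E_k}$ and $f_k/\sqrt{E_k}$ are bounded in $W^{1,2}(D_1)$. Let $\bar h=J\bar y+\bar w$ and $\bar f$ be weak limits, regarded as functions of $x\in D_{1/2}$. Their Euclidean derivatives satisfy $\nabla\bar f=\bar y$, by (8).

If $F$ vanishes for $|x|\ge\frac12$, stationarity gives
$$\int_{D_1}N_k\langle D(\xi\circ u_k),Dv_k\rangle=O(\kappa_k)=o(E_k).\tag{10}$$
Take $F=\phi(x)$, divide by $\sqrt{E_k}$, and use Lemma 7. We obtain $\int\nabla^2\phi:\nabla\bar y=0$, so $\bar f$ is biharmonic.

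Next take $F=\langle\psi(x),w\rangle$, with $\psi\perp P_0\oplus JP_0$. Then $\xi=-J\psi-J\nabla_x\langle\psi,w\rangle$. The second term lies in $JP_0$ and contributes $O(E_k)$ to (10). So $\bar w$ is harmonic. In particular, the derivatives of $\bar f$ and $\bar h$ are bounded by constants on $D_{1/4}$.

Since $D\bar y(0)$ is symmetric, $D\bar h(0)$ is the restriction to $P_0$ of a skew-Hermitian matrix $H$. Compose $u_k$ with the left translation by $(-\sqrt{E_k}\,\bar h(0),0)$, the rotation $\exp(-\sqrt{E_k}H)$, and a vertical translation of size $O(\sqrt{E_k})$. This preserves (8) and (10). It subtracts from $\bar h$ its affine part and lets us arrange $\bar f(0)=0$. Now $|\bar h|\le C|x|^2$ and $|\bar f|\le C|x|^3$ on $D_{1/4}$.

Finally, test with $F=-\phi f$, where $\phi=\chi(|x|/2\lambda)^4$. Here $\xi=\phi(Jy+\frac12w)+fJ\nabla\phi$. Young's inequality in (10) gives
$$\int\phi N_k|Dh_k|^2\le C\int_{|x_k|\le4\lambda}\big(\lambda^{-2}|h_k|^2+\lambda^{-4}f_k^2\big)\,d\mu_k+o(E_k).$$
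By Lemma 7 and (9), we may pass to the limit on the right after dividing by $E_k$. The right side is therefore at most $(C\lambda^4+o(1))E_k$.

Left translations do not change the planes $P$. So the rescaled excess is at most $(C\lambda^2+\sqrt{1.1\lambda}+o(1))E_k$. Choose $\lambda$ small. ∎

Fix a small $\varepsilon_1$. Call a point **regular** for a limit if some rescaling at that point is $\varepsilon_1$-flat. This condition is open, both in the point and under convergence of limits. It holds wherever $u$ is a smooth conformal immersion inducing $V$ with constant multiplicity.

**Proposition 9.** *Let local solutions $u_k$ converge to $u$, and let $a$ be regular for $u$. In a fixed neighbourhood of $a$, for large $k$, the map $u_k$ is a smooth immersion and $N_k$ is constant. There $u_k$ converges smoothly to $u$, which is also an immersion.*

*Proof.* We drop the index $k$; all estimates are uniform in it.

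*Step 1: $C^{1,\beta}$ regularity.* After rescaling, Lemma 8 can be iterated at every point $b$ near $a$. We obtain planes $P_{b,j}$ with
$$\int_{D_{\lambda^j}(b)}|P-P_{b,j}|^2dV\le C\varepsilon_12^{-j}\mu(D_{\lambda^j}(b)),$$
together with
$$c(0.9\lambda)^j\le\operatorname{osc}_{D_{\lambda^j}(b)}v,\qquad s(b,\lambda^j)\le C(1.1\lambda)^j.$$
Define $\beta$ by $\lambda^\beta=2^{-1/2}$. Since $\mu$ is doubling, Campanato's criterion shows that the tangent plane agrees $\mu$-a.e. with a $C^\beta$ map within $C\sqrt{\varepsilon_1}$ of $P_0$. Also $g\circ u\in C^\beta$.

By Lemma 6 and continuity, $\mathcal J$ has one sign on all small discs near $a$. So $\det Dx$ has one sign. Conformality then says that $x$, or its conjugate, solves $x_{\bar\zeta}=\nu\,\overline{x_\zeta}$ with a small $C^\beta$ coefficient $\nu$. Schauder estimates give $x\in C^{1,\beta}$, and hence $u\in C^{1,\beta}$. The oscillation bound yields $c\,0.9^j\le|Dv(b)|+C2^{-j/2}$ for every $j$. So $|Dv|\ge c$.

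*Step 2: the multiplier.* Restrict to a neighbourhood that $x$ maps diffeomorphically onto a disc. Summing over $i$, put
$$\langle b_1,\xi\rangle=\tfrac12(X_\xi g)(\partial_iv,\partial_iv),\qquad b_0=(\partial_tg)(\partial_iv,\partial_iv).$$
Let $\psi$ be the Newtonian potential solving $-\Delta\psi=Nb_0$. For $\xi\in C_c^1$ with values in $\mathbb C^n$, define
$$\mathcal T(\xi)=\int Ng(\partial_i\xi,\partial_iv)+N\langle b_1,\xi\rangle+\partial_i\psi\,\omega(\xi,\partial_iv).$$
For $\xi=-J\nabla F\circ u$ we have $\partial_i(F\circ u)=\omega(\xi,\partial_iv)$. So stationarity says that $\mathcal T(\xi)=0$ for these $\xi$.

The functional $b\mapsto\mathcal T(-Jb(x))$, on vector fields $b$ on the disc, is bounded on $W^{1,2}_0$ and vanishes on gradients of test functions. By the de Rham–Nečas lemma, it equals $\int G\,d\langle b,dx\rangle$ for some $G\in L^2$.

Now test with $F=\phi(x)\langle e,z\rangle$, where $e\in\mathbb C^n$. This gives $\mathcal T(-\phi Je)=\int G\,d\phi\wedge\langle e,dv\rangle$. Since $\phi$ and $e$ are arbitrary,
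$$\partial_1(Ng\,\partial_1v+GJ\partial_2v)+\partial_2(Ng\,\partial_2v-GJ\partial_1v)=Nb_1-\partial_i\psi\,J\partial_iv.\tag{11}$$

*Step 3: ellipticity.* Regard $Y=(\partial_1v,\partial_2v,N,G)$ as the unknown. Add to (11) the identity $\partial_1\partial_2v=\partial_2\partial_1v$ and the gradients of the conformality and isotropy constraints. This is a system $\partial_i[\mathcal F^i(u,Y)]=\mathcal B$.

Its linearization has injective symbol. By rotation invariance, it suffices to check the covector $(1,0)$. An element $(e_1,e_2,\dot N,\dot G)$ of the kernel satisfies
$$e_2=0,\qquad g(e_1,\partial_1v)=\omega(e_1,\partial_2v)=0,\qquad Nge_1+\dot Ng\,\partial_1v+\dot GJ\partial_2v=0.$$
Pairing the last equation with $e_1$ gives $e_1=0$. Pairing it with $\partial_1v$ gives $\dot N=0$, and then $\dot G=0$.

We use the Schauder theory for systems $\partial_i(M^iY)=\partial_if^i+f^0$ with injective symbol, where $M^i,f^i\in C^\beta$ and $f^0\in L^\infty$. Their $L^2$ solutions are locally $C^\beta$. Solutions supported in a small disc satisfy
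$$\|Y\|_{C^\beta}\le C\Big(\sum_i\|f^i\|_{C^\beta}+\|f^0\|_\infty\Big).$$
Both facts follow by freezing coefficients and inverting with a Calderón–Zygmund operator.

First regard (11) as a linear system for $(N,G)$. This gives $N,G\in C^\beta$.

Next apply the estimate to a cutoff times a difference quotient of $Y$ in the full system. Up to terms bounded in $C^\beta$, the cutoff errors are smooth multiples of difference quotients of $\mathcal F^i(u,Y)$. A difference quotient of a $C^\beta$ function is the derivative of a function bounded in $C^\beta$. So these errors, and the difference quotient of $\mathcal B$, have the allowed form. We obtain $Y\in C^{1,\beta}$. The usual bootstrap then bounds all derivatives.

Finally, test (11) with $\xi=\phi^j\partial_jv$. The terms with $G$ and $\psi$ vanish by isotropy, leaving $\int N\,\partial_j(|Dv|_g^2\phi^j)=0$. So $N$ is constant. ∎

## 6. Classification of cones

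Call a limit on $\mathbb C^*=\mathbb C\setminus\{0\}$ with $\kappa=0$ **conical** if:

* **(C1)** $u$ never takes the value $0$, and $Q=0$ $V$-a.e.;
* **(C2)** $u(b)\to0$ as $b\to0$, and $s(b,|b|/8)\to\infty$ as $b\to\infty$;
* **(C3)** $\int_{D_r\setminus\{0\}}\mathcal DF\,dV=0$ whenever $F$ is constant near $0$ and vanishes near $u(\partial D_r)$.

For a limit on all of $\mathbb C$ with $\kappa=0$ and $u(0)=0$, conditions (C2) and (C3) follow from Lemma 4 and stationarity.

**Lemma 10.** *Let limits $u_k$ converge to $u$ on $\mathbb C^*$, with $\kappa_k\to0$. Suppose that on each compact $K\subset\mathbb C^*$, the maps $u_k$ eventually omit $0$ and $\int_KQ\,dV_k\to0$. Then (C1) holds. In particular, every blow-up of a limit is conical.*

*Proof.* If $u(b)=0$, choose a disc $U$ around $b$ by Lemma 4(b), and a small $R$. Lemma 3(2) gives $\Theta(U,R)\ge c$. But Lemma 3(1) gives $\limsup\Theta_k(U,R)\le0$, a contradiction. So $u$ omits $0$, and $Q=0$ by continuity. The last assertion follows from Lemma 4(e), the finiteness of fibres, and the scale invariance of $Q\,dV$. ∎

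**Proposition 11.** *Every conical limit is $(\Phi,0)$ for a cone map $\Phi$, with constant multiplicity. In particular, it is regular on $\mathbb C^*$.*

*Proof.* First, $u(b)\to\infty$ as $b\to\infty$. Otherwise (C2), Lemma 4(b) and (L) would give infinitely many disjoint discs, each carrying mass $c$ into a fixed ball. This contradicts (A).

*Step 1: $t=0$, and $z\in P$ $V$-a.e.* By (6) and (T), $\vartheta_0\circ u$ is constant. It is not $\pm\pi/2$, since then $v=0$ and $u$ would be constant. So $t=c_0\varrho$ for some $c_0\in\mathbb R$. Formula (6) gives $(Jz)^P=c_0z^P$ and $|z^P|^2=2\varrho/(1+c_0^2)$.

By (5) and (C3),
$$c_0\int\varrho F''(\varrho)\,d\mu=0$$
for every $F\in C_c^\infty([0,\infty))$ that is constant near $0$. To remove the last restriction, apply this to $F-\chi(\varrho/\epsilon)(F-F(0))$ and use dominated convergence. Taking $F$ convex shows that $c_0=0$.

*Step 2: if a fixed unit vector $e$ lies in $P$ $V$-a.e., the proposition holds.* We adapt the gluing argument of [PR, §VIII]. Let $v'$ be the component of $v$ orthogonal to $e$. By (A), the preimage $\{v'=0\}$ of the line $\mathbb Re$ has no mass. So $Dv=0$ a.e. on it.

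Elsewhere $P=\operatorname{span}(e,v')$, so (T) shows that $v'/|v'|$ is locally constant. The limit is thus planar on each component of $\{v'\ne0\}$. By Lemma 7, we can choose a sign on each component so that
$$\varphi=\langle v,e\rangle\pm i|v'|$$
is holomorphic there. Then $\varphi$ is continuous, lies in $W^{1,2}_{loc}(\mathbb C^*)$, and satisfies $\varphi_{\bar\zeta}=0$ a.e. Since $|\varphi|=|v|$, it is a nonzero multiple of a positive power of $\zeta$.

The components are therefore sectors. Near a point of a dividing ray, the image consists of two half-planes $\mathbb Re+\mathbb R_+\nu_i$ with multiplicities $m_i$, where $\nu_i\perp e$ are unit vectors. Put $\nu=m_1\nu_1+m_2\nu_2$. Test with $F=\phi\,\langle J\nu,z\rangle$, where $\phi\ge0$ is a small bump function. Along $\mathbb Re$ we have $\xi=\phi\nu$, so the divergence theorem gives $\nu=0$. Adjacent half-planes are therefore opposite. The limit is planar on $\mathbb C^*$, and Lemmas 5 and 7 finish this step.

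*Step 3: the nonregular points are isolated in $\mathbb C^*$.* By Step 1, every blow-up at $b\ne0$ satisfies the hypothesis of Step 2, with $e$ the direction of $v(b)$. It is therefore regular on the unit circle. If nonregular points $b_k\ne b$ converged to $b$, blowing up with radii $|b_k-b|$ would contradict the openness of regularity.

*Step 4: the link.* The regular set is connected. Near each of its points, the image has the form $e^\tau\Gamma(\sigma)$. Here $\Gamma$ is a unit speed curve in the unit sphere with $\langle J\Gamma,\Gamma'\rangle=0$. In the conformal coordinates $(\tau,\sigma)$, after dividing by $N$, equation (11) reads
$$\Gamma''+\Gamma+G_\tau J\Gamma'-G_\sigma J\Gamma=0.$$
Pairing with $J\Gamma$ gives $G_\sigma=0$, and then $G_\tau$ is constant. Hence
$$\Gamma(\sigma)=e^{i\nu\sigma}A'+e^{-i\sigma/\nu}B'$$
for some $\nu>0$. The constraints force $A'$ and $B'$ to be Hermitian orthogonal, with $|B'|=\nu|A'|$. By connectedness, the same complete curve occurs at every regular point.

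Some nonempty level set of $|v|$ avoids the countable set of nonregular points. It is a compact smooth curve. So $\Gamma$ is periodic, and $\nu^2=p/q$ with $p,q$ coprime.

Thus $v$ takes values in the image of an injective cone map $\Phi_0$. The map $\Phi_0^{-1}\circ v$ is continuous, and it is conformal off a discrete set. So it is holomorphic or antiholomorphic on $\mathbb C^*$. It has no zero, tends to $0$ at $0$, and tends to $\infty$ at $\infty$. It is therefore a monomial in $\zeta$ or $\bar\zeta$, and $v$ is a cone map. The multiplicity is constant on the regular set, and $\mu$ has no atoms. ∎

## 7. Counting singular points

**Lemma 12.** *Fix $0<\sigma<\sqrt2-1$. Let $u$ be a local solution with $\overline D_4(a)\subset\Omega$. For all but $C(\Lambda,\sigma)$ of the radii $r=2^{-j}$, $j\ge0$:*

1. *every point with $r/2\le|\zeta-a|\le r$ is regular;*
2. *either $s(a,r/2)\le2^{-1-\sigma}s(a,r)$, or $v$ is smooth on $D_r(a)$ with $r^2|D^2v|\le s(a,r)$.*

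*Proof.* Normalize at $u(a)$. Call $r\le1/k$ *$k$-good* if, on the annulus $r/k\le|\zeta-a|\le kr$, the map $u$ omits $0$ and $\int Q\,dV\le1/k$. By Lemma 4, all but $C(\Lambda,k)$ dyadic radii are $k$-good.

We claim that for some $k=k(\Lambda,\sigma)$, every $k$-good radius has both properties. Otherwise, rescale counterexamples with $k\to\infty$. The sizes of the metrics tend to zero by Lemma 4(d). By Lemma 10 and Proposition 11, the limit is a cone map, so property 1 eventually holds.

If $pq\ge2$, the limit has $s(0,\frac12)\le2^{-\sqrt2}s(0,1)$. If $pq=1$, the limit is linear and the convergence is smooth on $\overline D_1$. In either case property 2 eventually holds, a contradiction. ∎

The next counting argument is in the spirit of quantitative stratification [CN].

**Lemma 13.** *Let $S'\subset\mathbb C$ be finite. Suppose that for each $a\in S'$, at most $K$ of the annuli $\{2^{-j-1}<|\zeta-a|\le2^{-j}\}$, $j\in\mathbb Z$, meet $S'$. Then $\#S'\le C^K$.*

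*Proof.* The case $K=0$ is trivial. Split $S'$ into $C$ pieces of diameter less than $\frac14\operatorname{diam}S'$. Each $a\in S'$ has a point of $S'$ at distance at least $\frac12\operatorname{diam}S'$. The annulus containing that point misses the piece containing $a$. So each piece satisfies the hypothesis with $K-1$. ∎

**Proof of Theorem B, and of discreteness in Theorem A.** By covering and rescaling, it suffices to work on $D_{1/2}$ with a local solution whose domain contains $\overline D_5$.

Lemmas 12 and 13 bound the number of nonregular points in $D_{1/2}$. Off these points, Proposition 9 shows that $u$ is a smooth immersion and $N$ is locally constant. So $N$ is constant, and $S$ is exactly the set of nonregular points.

For $a\in D_{1/2}$, let $r_a$ be the largest dyadic radius at most $1$ for which the second alternative of Lemma 12(2) holds. Put $r_a=0$ if there is none. Iterating the first alternative gives
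$$s(a,r)\le Cr^{1+\sigma}s(a,1)\qquad(r_a\le r\le1).$$
For $r<r_a$, use Taylor's formula and the bound on $D^2v$. In both ranges, $v$ is within $Cr^{1+\sigma}s(a,1)$ of an affine map on $D_r(a)$. Campanato's criterion gives the $C^{1,\sigma}$ bound for $v$. The identity $Dt=\omega(v,Dv)$ gives it for $t$.

The constants $N$ are bounded by Lemma 3(3). The convergence assertions now follow from the Arzelà–Ascoli theorem and Proposition 9. ∎

## 8. Uniqueness of the tangent cone

We finish the proof of Theorem A by the integrability method of Allard and Almgren [AA]. Take $a=0$, normalize at $u(0)$, divide by $N$, and write $\zeta=e^{\tau+i\theta}$.

By Propositions 9 and 11, the rescalings at $0$ subconverge smoothly on $\mathbb C^*$ to cone maps. Normalized cone maps of different types are a definite distance apart. By continuity in the radius, only one type $(p,q)$ occurs. We have $pq\ge2$, since otherwise $0$ would be regular. Put $\ell=\sqrt{pq}$, and let $\mathcal C$ be the manifold of cone maps of this type.

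With $I_\tau=[\tau-1,\tau+1]\times S^1$, define
$$\epsilon(\tau)=\frac{\operatorname{dist}_{C^2(I_\tau)}(v,\mathcal C)}{s(0,e^\tau)},\qquad\bar\epsilon(T)=\sup_{\tau\le T}\epsilon(\tau)+e^{\gamma T}.$$
Both tend to zero at $-\infty$.

**Claim.** *There is $L>0$ such that $\bar\epsilon(T-L)\le\frac12\bar\epsilon(T)$ for all $T\le-L$.*

Suppose not. Then there are $T_k\le-k$ and $\tau_k\le T_k-k$ with $\epsilon(\tau_k)\ge\epsilon_k/3$, where $\epsilon_k=\bar\epsilon(T_k)$. Let $u_k$ be the rescaling with radius $e^{\tau_k}$ and scale $s(0,e^{\tau_k})$. Lemma 4(d) gives $\kappa_k=o(\epsilon_k)$.

Let $\Phi_k\in\mathcal C$ be closest to $v_k$ on $I_0$. We may assume $\Phi_k\to\Phi$. Put $\dot v_k=(v_k-\Phi_k)/\epsilon_k$. Comparing the closest cone maps on consecutive bands gives
$$\limsup_k\|\dot v_k\|_{C^2(I_\tau)}\le C(1+|\tau|)e^{\ell\tau}.\tag{12}$$

Locally, equation (11) reads
$$\Delta v_k+\partial_\tau G_k\,J\partial_\theta v_k-\partial_\theta G_k\,J\partial_\tau v_k=O(\kappa_k)\quad\text{in }C^\infty.\tag{13}$$
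This determines $dG_k$ from $Dv_k$ and $D^2v_k$, up to $O(\kappa_k)$. Every member of $\mathcal C$ has $dG=(q-p)d\tau$. Hence
$$\limsup_k\epsilon_k^{-1}|dG_k-(q-p)d\tau|\le C,$$
with $C$ independent of $\tau$.

Subtract the elliptic systems of Proposition 9 for $v_k$ and $\Phi_k$. Schauder estimates show that $\dot v_k$ is bounded in $C^\infty_{loc}$. In the limit we obtain a map $\dot v$ and a bounded closed 1-form $c_1d\tau+c_2d\theta$ on the cylinder, with
$$\Delta\dot v+(q-p)J\dot v_\theta+c_1J\Phi_\theta-c_2J\Phi_\tau=0.\tag{14}$$

*The functions $c_1,c_2$ are constant.* For a conformal Lagrangian immersion $v$ into $\mathbb C^2$, Dazord's identity reads
$$|\partial_1v|^2\,\partial_i\arg\det\nolimits_{\mathbb C}(\partial_1v,\partial_2v)=\sum_j\langle\partial_{ij}v,J\partial_jv\rangle=\langle\Delta v,J\partial_iv\rangle.$$
Its derivation uses only the constraints and their first derivatives.

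Project $v_k$ onto the complex 2-plane containing $\Phi_k$. The discarded component is $O(\epsilon_k)$, and it enters the constraints quadratically. So the projection satisfies this identity up to $o(\epsilon_k)$, and it also satisfies (13). It follows that $*dG_k$ is closed up to $o(\epsilon_k)$. Thus $c_1$ and $c_2$ are bounded harmonic functions on the cylinder, and hence constant.

*Solving (14).* On the Fourier mode $e^{im\theta}$, the homogeneous equation is $f''=m(m+q-p)f$. We have $m(m+q-p)=\ell^2$ only for $m=p$ and $m=-q$. The bound (12), valid on the whole line, excludes all other modes, as well as the solutions $e^{-\ell\tau}$. Therefore
$$\dot v=\dot\Phi-\frac{c_1\tau}{2\ell}J\Phi_\theta+\frac{c_2\tau}2J\Phi,$$
where $\dot\Phi$ has the form (2) with unconstrained coefficients $\dot A,\dot B$.

*Both constants vanish.* Since $t_k$ is single valued, $\oint\omega(v_k,\partial_\theta v_k)\,d\theta=0$. Linearizing gives $\oint\omega(\dot v,\Phi_\theta)\,d\theta=0$. The coefficient of $\tau e^{2\ell\tau}$ shows that $c_1=0$. The remaining term is the linearization of the condition $|A|=|B|$.

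Now test stationarity on a large disc with $F=F(\varrho)$, compactly supported and equal to $1$ near $0$. By (4) and (5),
$$\int F''(\varrho_k)\,D\varrho_k\cdot Dt_k=O(\kappa_k).$$
On the support of $F''$ we have $Dt_k=O(\epsilon_k)$, $\partial_\theta\varrho_k\to0$, and
$$\epsilon_k^{-1}\partial_\tau t_k\to\omega(\Phi,\dot v_\tau-\ell\dot v)=c_2\varrho.$$
So $0=c_2\int_0^\infty\varrho F''\,d\varrho=c_2$.

Thus $\dot v=\dot\Phi$. Linearizing $\langle\partial_\tau v_k,\partial_\theta v_k\rangle=O(\kappa_k)$ gives the linearized Hermitian orthogonality of $A$ and $B$. So $\dot v$ is tangent to $\mathcal C$ at $\Phi$. This implies $\epsilon(\tau_k)=o(\epsilon_k)$, a contradiction. The claim is proved.

By the claim, $\epsilon(\tau)\le Ce^{\gamma'\tau}$ for some $\gamma'>0$. The coefficients of the closest cone maps on consecutive bands differ by a relative error $Ce^{\gamma'\tau}$. They therefore converge at that rate to a nonzero limit. This gives the expansion of $v$ in Theorem A.

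The estimate for $t$ follows from $Dt=\omega(v,Dv)$ and $\omega(\Phi,D\Phi)=0$. Finally, $\ell\ge\sqrt2$, so $|Dv|\le C|\zeta|^{\sqrt2-1}$ and $|D^2v|\le C|\zeta|^{\sqrt2-2}$. Hence $u\in C^{1,\sqrt2-1}$ near $0$. ∎

## 9. Proof of Theorem C

Lemma 1 with $U=\Sigma$ gives (A) with $\Lambda=C(M)\mathcal A$. Contact fields correspond to functions $F=-\frac12\alpha(W)$ on $M$, and the hypothesis on the Reeb flow says that $\mathcal D_g1=0$.

Call a conformally embedded cylinder $Z\subset\Sigma$ **balanced** if $\int_U\mathcal D_gF\,dV=0$ for every subcylinder $U\Subset Z$ and every $F$ that is locally constant near $u(\partial U)$.

A punctured coordinate disc is balanced. Indeed, $U$ is then a difference of two discs, and on each we can subtract from $F$ its constant boundary value. Under the PHSLV$^*$ condition, every cylinder is balanced.

**Lemma 14.** *In a balanced cylinder, at most $C(M,\mathcal A)$ of the bands $Z_j=[j,j+1]\times S^1$ meet $S$.*

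*Proof.* It suffices to treat finite cylinders. Discard boundedly many bands and split the rest into boundedly many cylinders. We may then assume that the cylinder has small mass and that its boundary circles have short images. By (L) and connectedness, its whole image is small. So $u$ is a local solution on it.

Ignore the bands next to the ends, and put $s_j=\operatorname{diam}u(Z_j)$. Lemma 4 gives $s_j^2\le C\mu(Z_j)$.

For $i\le j$, let $U$ be the interior of $Z_i\cup\dots\cup Z_j$. Put $R=\operatorname{diam}u(U)$ and $\rho=s_i+s_j$. We claim that
$$R\le C\rho.\tag{15}$$
We may assume that $R/\rho$ is large. Normalize at a point of $u(U)$. Modify the function $t$ in one or two balls of radius $C\rho$, so that the result $F$ is locally constant near $u(\partial U)$.

On these balls $|\nabla t|\le CR$, so $|\mathcal D_gF|\le CR/\rho$. Elsewhere on $u(U)$ we have $\mathcal D_gF\ge1$. The balancing condition and (A) give $\mu(U)\le C\rho R$. By connectedness, some point of $u(U)$ is at distance at least $cR$ from $u(\partial U)$. So (L) gives $\mu(U)\ge cR^2$, which proves (15).

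Choose $j_0$ minimizing $s_j$, and normalize at a point of $u(Z_{j_0})$. By symmetry it suffices to treat $j\ge j_0$. By (15), $\mathfrak r\le Cs_j$ on $Z_{j_0}\cup\dots\cup Z_j$. So (A) gives $\sum_{i=j_0}^js_i^2\le Cs_j^2$. Iterating this inequality yields
$$s_i\le Ce^{-c(j-i)}s_j\qquad(j_0\le i\le j).\tag{16}$$

The integral of $Q$ over the cylinder is bounded, by Lemma 3(1) with $U=\Sigma$. The number of zeros of $u$ on it is bounded by Lemma 4. Hence, for each $k$, all but $C(M,\mathcal A,k)$ indices $j$ have the following properties:

* $j$ is at distance more than $k$ from $j_0$ and from the ends;
* on $Z_{j-k}\cup\dots\cup Z_{j+k}$, the map $u$ omits $0$ and $\int Q\,dV\le1/k$.

Suppose that for every $k$, some solution has a singular point in such a band. Translate that band to $Z_0$, dilate by $1/s_j$, and pass to a limit on $\mathbb R\times S^1=\mathbb C^*$. Lemma 10 gives (C1). The bound $\mathfrak r\le Cs_i$ on $Z_i$, together with (16) and Lemma 4(a), gives (C2). The balancing condition gives (C3). By Proposition 11 the limit is regular, which contradicts the openness of regularity. ∎

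Let $D_2\subset\Sigma$ be any conformal disc. Apply Lemma 14 to $D_1(a)\setminus\{a\}$ for each $a\in S\cap D_{1/2}$. Lemma 13 then gives $\#(S\cap D_{1/2})\le C(M,\mathcal A)$. Covering $\Sigma$ by finitely many such discs $D_{1/2}$ proves the first assertion.

For the second assertion, use the thick–thin decomposition of a constant curvature metric. It covers $\Sigma$ by such discs and by embedded cylinders, their number being bounded in terms of the genus. Each cylinder is balanced, so only boundedly many of its bands meet $S$. Each of these bands is covered by boundedly many discs as above. ∎
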